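\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rephrased}{Lemma~\ref{lem:trail} (Rephrased)}

\title{Nearly Spanning Cycles in Regular Graphs\\ of Large Cyclic Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bondy conjectured that cyclically $4$-edge-connected cubic graphs have cycles of linear length, and Thomassen conjectured that cubic graphs of sufficiently large cyclic connectivity are Hamiltonian. Each conjecture would imply that some fixed cyclic connectivity forces a cycle of linear length. This has remained open; to our knowledge, the best lower bound for every fixed cyclic connectivity was $\Omega(n^{0.8})$. We settle the question in a strong form: every cyclically $k$-edge-connected cubic graph on $n$ vertices has a cycle of length $(1-O(k^{-1/16}))n$. This proves Bondy's conjecture with $4$ replaced by a larger constant, and an asymptotic version of Thomassen's conjecture.

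The proof treats the cycle as a bounded-degree subset tour. We cover almost all vertices by disjoint subgraphs that can be traversed several times. We then connect these subgraphs by a spanning tree whose edges are paths, and correct its parity along reserved paths.

The result extends to regular graphs of any fixed degree. In particular, connected vertex-transitive graphs of fixed degree and growing girth have cycles through all but $o(n)$ vertices.
\end{abstract}

\section{Introduction}

The length of a longest cycle in a cubic graph is a classical subject of graph theory. Ordinary connectivity, which is at most three in these graphs, gives only a weak guarantee. Bondy and Simonovits~\cite{BS} constructed $3$-connected cubic graphs on $n$ vertices whose longest cycles have length $O(n^{0.95})$. The lower bound for this class was raised to $\Omega(n^{0.694})$ by Jackson~\cite{Jackson}, to $\Omega(n^{0.753})$ by Bilinski, Jackson, Ma, and Yu~\cite{BJMY}, and to $\Omega(n^{0.8})$ by Liu, Yu, and Zhang~\cite{LYZ}.

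The examples with only short cycles are built from nested $3$-edge cuts, and cyclic connectivity is the standard way to exclude such cuts. A connected graph is \emph{cyclically $k$-edge-connected} if deleting fewer than $k$ edges never leaves two components that both contain cycles. Bondy conjectured that every cyclically $4$-edge-connected cubic graph has a cycle of length $\Omega(n)$; see~\cite{FJ}. Thomassen conjectured that, for some $k$, every cyclically $k$-edge-connected cubic graph is Hamiltonian; see~\cite{MM}. The two conjectures share a weaker consequence: \emph{there are $k$ and $c>0$ such that every cyclically $k$-edge-connected cubic graph has a cycle of length at least $cn$}. To our knowledge, this was open, and no bound better than $\Omega(n^{0.8})$ was known for any fixed $k$.

In this paper, we prove this statement, and we show that $c$ can be arbitrarily close to $1$. We do not prove either conjecture in full: the connectivity we need is a large constant rather than $4$, and our cycle may miss a small fraction of the vertices.

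\medskip

Our view of a cycle as a bounded-degree tour follows the work of Lee, Kwak, and An~\cite{LKA} on bounded-degree traveling salesman problems, where a connected Eulerian multigraph of small degree is assembled from a tree and a $T$-join. Two ideas in that work have analogues in our proof. The first is that the degree violation drops when the initial tree is a spanning tree instead of a Steiner tree, which was used earlier by Friggstad and Mousavi~\cite{FM}. The second is that edges which have been paid for, but are not needed for connectivity, can carry the $T$-join.

A cycle is a tour with degree bound two and no violation at all. A Steiner tree is therefore of no use to us, since a branching at an ordinary vertex cannot be repaired by adding edges. Instead, we create terminals that tolerate repeated visits, take a spanning tree on these terminals whose edges are paths, and route the $T$-join along redundant paths. The theorems of~\cite{LKA} do not apply directly, as they duplicate edges and allow a violation at every vertex. We obtain the paths from a theorem of West and Wu~\cite{WW}, which gives the following.

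\begin{lemma}[Informal]\label{lem:trail}
If a set of terminals is $20$-edge-connected and all other vertices have degree at most three, then some closed trail visits every terminal and repeats no other vertex.
\end{lemma}

Most of the work lies in creating the terminals. We first set aside a small, well-connected subgraph. In the rest of the graph we pack subdivided cliques, each joined to a path much longer than the clique itself. These become the terminals, and their long paths contain almost all vertices.

\begin{restatable}{theorem}{thmcubic}\label{thm:cubic}
For every $\epsilon\in(0,1)$ there is $k=O(\epsilon^{-16})$ such that every cyclically $k$-edge-connected cubic graph on $n$ vertices has a cycle of length at least $(1-\epsilon)n$.
\end{restatable}

Larger degrees reduce to the cubic case through a degree-bounded matroid base.

\begin{restatable}{theorem}{thmregular}\label{thm:regular}
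For every $d\ge3$ and $\epsilon\in(0,1)$ there is $k$ such that every cyclically $k$-edge-connected $d$-regular graph on $n$ vertices has a cycle of length at least $(1-\epsilon)n$.
\end{restatable}

A connected $d$-regular vertex-transitive graph with $d\geq 3$ and girth $g\ge5$ is cyclically $(d-2)g$-edge-connected. This was shown by Nedela and \v{S}koviera~\cite{NS} for $d=3$ and by Wang and Zhang~\cite{WZ} for $d\ge4$. Hence Theorem~\ref{thm:regular} gives an asymptotic form of Lov\'asz's conjecture for graphs of large girth.

\begin{corollary}
For every $d\ge3$ and $\epsilon\in(0,1)$ there is $g$ such that every connected $d$-regular vertex-transitive graph with $n$ vertices and girth at least $g$ has a cycle of length at least $(1-\epsilon)n$.
\end{corollary}

Our proof uses the large girth that large cyclic connectivity forces. The following variant of the construction in~\cite{BS} shows that girth alone would not suffice.

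\begin{restatable}{observation}{obsgirth}\label{obs:girth}
For every $g$ there are $\alpha<1$ and infinitely many $3$-connected cubic graphs of girth at least $g$ whose longest cycles have length $O(n^\alpha)$.
\end{restatable}

\paragraph*{Related work.}
The dominating cycle conjecture would give cycles of length $3n/4$ in cyclically $4$-edge-connected cubic graphs; see~\cite{FJ,MM}. M\'a\v{c}ajov\'a and Maz\'ak~\cite{MM} constructed cyclically $4$-, $5$-, and $6$-edge-connected cubic graphs in which every cycle misses a constant fraction of the vertices. Almost all cubic graphs are Hamiltonian~\cite{RW}, as are graphs with sufficiently strong expansion~\cite{DMMPS}. Cyclic connectivity gives no expansion at large scales: our graphs may be split into two equal halves by deleting a bounded number of edges. Segal and Verstraete~\cite{SV} recently found cycles of polynomial length in $15$-tough graphs, a class that contains no cubic graph other than $K_4$. For long cycles in general vertex-transitive graphs, see Buci\'c, Christoph, Pokrovskiy, and Steiner~\cite{BCPS} and the references there.

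Several of our ingredients have a long history. Correcting the parity of a tree goes back to Christofides~\cite{Christofides} and Serdyukov~\cite{Serdyukov}, and doing so inside a second, edge-disjoint tree to Jaeger~\cite{Jaeger}. Larman and Mani~\cite{LM} used subdivided cliques to link prescribed pairs of vertices. Reserving a random set for later connections is standard in the study of Hamiltonicity~\cite{RRS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Basic Facts}

Graphs are finite and simple unless they are called multigraphs. For $G=(V,E)$ and $A\subseteq V$, let $\delta(A)$ be the set of edges with exactly one end in $A$, and write $n=|V|$. For $T\subseteq V$, a \emph{$T$-join} is an edge set whose odd-degree vertices are exactly those of $T$. A connected multigraph has a $T$-join whenever $|T|$ is even. A set $X\subseteq V$ is \emph{$j$-edge-connected in $G$} if it stays within one component whenever fewer than $j$ edges are deleted. We use the Chernoff bound in the form $\Pr[Z<\mu/2]\le e^{-\mu/8}\le 8/\mu$, where $Z$ is binomial with mean at least $\mu$.

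The graphs $K_4$, $K_5$, and $K_{3,3}$ are Hamiltonian, and we exclude them from now on.

\begin{lemma}\label{lem:basic}
Let $G$ be $d$-regular and cyclically $k$-edge-connected, where $k\ge d\ge3$.
\begin{enumerate}
\item[(a)] If $\emptyset\ne A\subsetneq V$ and $|\delta(A)|<k$, then $A$ or $V\setminus A$ has fewer than $|\delta(A)|/(d-2)$ vertices.
\item[(b)] The girth of $G$ is at least $k/(d-2)$.
\item[(c)] $G$ has a $2$-factor.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), one side induces a forest. A forest on $a\ge1$ vertices sends at least $(d-2)a+2$ edges to the other side, which proves (a). It also shows that $G$ is $d$-edge-connected.

A shortest cycle, of length $g$, is induced and sends $(d-2)g$ edges to the other vertices. If $(d-2)g<k$, then (a) gives $n<2g$. By the Moore bound, this holds only for the three excluded graphs.

For even $d$, part (c) is Petersen's $2$-factor theorem. For odd $d$, the graph has a perfect matching because it is $d$-regular and $d$-edge-connected, and we apply Petersen's theorem after deleting this matching.
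\end{proof}

\begin{lemma}[Contraction]\label{lem:contract}
Let $G$ be as in Lemma~\ref{lem:basic}. Suppose that $V$ is partitioned into connected sets, each with between $q$ and $Q$ vertices, and that $k\ge2d^2qQ$. Then contracting these sets gives a $q$-connected graph.
\end{lemma}

\begin{proof}
The girth exceeds $(d+1)qQ$, so there are more than $q$ sets. Suppose that $S$ is a union of fewer than $q$ sets and that $V\setminus S$ splits into nonempty unions of sets $A$ and $A'$ with no edge between them. Then $|\delta(A)|\le d|S|<dqQ<k$. By Lemma~\ref{lem:basic}(a), we may assume that $|A|<dqQ$. Thus $A\cup S$ has fewer vertices than the girth and induces a forest.

A component of $G[A]$ is a tree with at least $q$ vertices, so it sends at least $q+2$ edges to $S$. Two of these edges end in the same connected set. They close a cycle in $G[A\cup S]$, a contradiction.
\end{proof}

\subsection{Known Results}

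\paragraph*{Connectors.}
For $X\subseteq V$, an \emph{$X$-connector} is a family of edge-disjoint paths with both ends in $X$ such that replacing each path by a single edge gives a connected multigraph on $X$.

\begin{lemma}[West and Wu~\cite{WW}]\label{lem:ww}
If $X$ is $10j$-edge-connected in a graph, then the graph contains $j$ pairwise edge-disjoint $X$-connectors.
\end{lemma}

\paragraph*{Sparse certificates.}
\begin{lemma}[Nagamochi and Ibaraki~\cite{NI}]\label{lem:ni}
Every $j$-connected graph on $m$ vertices has a $j$-connected spanning subgraph with at most $jm$ edges.
\end{lemma}

\paragraph*{Subdivided cliques.}
\begin{lemma}[Bollob\'as and Thomason~\cite{BT}; Koml\'os and Szemer\'edi~\cite{KS}]\label{lem:tk}
There is a positive integer $C$ such that, for every $r$, every graph with $m$ vertices and more than $Cr^2m$ edges contains a subdivision of $K_r$.
\end{lemma}

\section{Cubic Graphs}\label{sec:cubic}

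\subsection{Existence of a Closed Trail}

We first prove the formal version of Lemma~\ref{lem:trail}.

\begin{rephrased}
\emph{Let $H$ be a graph, and let $X$ be a set of at least two vertices that is $20$-edge-connected in $H$. If every vertex outside $X$ has degree at most three, then $H$ has a closed trail that visits every vertex of $X$ and visits every other vertex at most once.}
\end{rephrased}

\begin{proof}
Lemma~\ref{lem:ww} gives two edge-disjoint $X$-connectors. Let $H_1$ and $H_2$ be the corresponding connected multigraphs on $X$. Take a spanning tree $F$ of $H_1$, let $T$ be its set of odd-degree vertices, and take a $T$-join $J$ of $H_2$. The disjoint union $F\uplus J$ is connected and has only even degrees, so it has an Euler tour.

Replace each edge of the tour by the path it represents. These paths are edge-disjoint, so we obtain a closed trail through $X$. A trail that visits a vertex twice uses four of its edges, which is impossible outside $X$.
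\end{proof}

\subsection{Blocks and the Backbone}

Fix $\epsilon\in(0,1)$, and define
\[
\gamma=\frac1{\lceil22/\epsilon\rceil},\qquad
r=21+\frac{250}{\gamma},\qquad
\ell=\frac{65Cr^2}{\gamma^3},\qquad
L=\frac{16\ell}{\gamma^3},\qquad
k=2160L^2 .
\]
Here $r$, $\ell$, $L$, and $k$ are integers, $L\ge10^7\gamma^{-8}$, and $k=O(\epsilon^{-16})$. Let $G$ be a cyclically $k$-edge-connected cubic graph. By Lemma~\ref{lem:basic}, it has girth at least $k$ and a $2$-factor. Let $M$ be the perfect matching formed by the edges outside this $2$-factor.

Cut the cycles of the $2$-factor into vertex-disjoint paths that cover $V$, each with between $L$ and $2L$ vertices. We call these paths \emph{blocks} and denote their number by $N$, so that
\[
NL\le n\le2NL .
\]
Since $8L<k$, any four blocks together induce a forest. In particular, every edge of $M$ joins two different blocks, and any two blocks are joined by at most one edge. Two blocks are \emph{neighbors} if an edge of $M$ joins them. Each block has between $L$ and $2L$ neighbors.

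The next lemma reserves the vertices through which the tree and the join will run.

\begin{lemma}\label{lem:backbone}
There is a set $\mathcal B$ of at most $\gamma^2N$ blocks, some of which are called \emph{centers}, with the following properties.
\begin{enumerate}
\item[(a)] Every block outside $\mathcal B$ has at least $20$ neighbors that are centers.
\item[(b)] Let $B$ be the subgraph of $G$ induced by the blocks in $\mathcal B$. Then $V(B)$ can be partitioned into connected \emph{parts}, each containing exactly one center, whose contraction turns $B$ into a $20$-connected graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Select each block independently with probability $p=\gamma^2/82$. Declare a block to be a center if it is selected or has fewer than $20$ selected neighbors. As $pL\ge40$, the latter event has probability at most $8/(pL)\le p$. Hence some outcome has at most $2pN$ centers, and we fix it. Every other block has at least $20$ neighbors that are centers.

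Assign each of these other blocks to one neighboring center. A center together with the blocks assigned to it forms a \emph{region}. Regions are connected and have between $L\geq 20$ and $2L(2L+1)\le6L^2$ vertices. Lemma~\ref{lem:contract}, with $q=20$ and $Q=6L^2$, shows that contracting the regions gives a $20$-connected graph. By Lemma~\ref{lem:ni}, this graph has a $20$-connected spanning subgraph with at most $40pN$ edges. Represent each of these edges by an edge of $G$.

Let $\mathcal B$ consist of the centers and the blocks that contain an end of a representing edge. Then $|\mathcal B|\le2pN+80pN=\gamma^2N$, and (a) holds. For (b), take as parts the intersections of $V(B)$ with the regions. Each part is connected because it consists of a center and some of its neighbors. All representing edges lie in $B$, so the contracted graph is $20$-connected.
\end{proof}

We call $B$ the \emph{backbone}.

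\subsection{Packing the Terminals}

The first $\gamma L$ vertices of a block form one of its two \emph{ends}, and the last $\gamma L$ vertices form the other. The remaining vertices form its \emph{middle}. The terminals of our tour will be the following objects.

\begin{definition}\label{def:unit}
A \emph{unit} consists of a vertex set $U\subseteq V\setminus V(B)$, twenty edges from $U$ to twenty different centers, called \emph{ports}, and a set of blocks contained in $U$, called its \emph{load}. We require that, for every nonempty collection of disjoint pairs of ports, $G[U]$ contains vertex-disjoint paths, one for each pair, such that
\begin{itemize}
\item each path joins the endpoints in $U$ of the two ports in its pair, and
\item the paths together contain the middle of every block in the load.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:units}
There are pairwise vertex-disjoint units whose loads together contain all but at most $10\gamma N$ blocks.
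\end{lemma}

We prepare the proof by setting aside short paths that will link blocks to one another. Let $m=\gamma^2L/4=4\ell/\gamma$.

\begin{lemma}\label{lem:joints}
There are vertex-disjoint paths called \emph{joints}, each lying within a block outside $\mathcal B$ and having between $\ell$ and $2\ell$ vertices, and a set $\mathcal C$ of at least $(1-7\gamma)N$ blocks outside $\mathcal B$, such that
\begin{itemize}
\item no block of $\mathcal C$ contains a joint, and
\item each end of each block of $\mathcal C$ sends at least $m$ edges of $M$ to joints.
\end{itemize}
\end{lemma}

\begin{proof}
At most $2\gamma^2LN$ edges of $M$ meet the backbone. So at most $4\gamma N$ blocks outside $\mathcal B$ have an end that sends more than $\gamma L/2$ edges of $M$ to the backbone. Call the other blocks outside $\mathcal B$ \emph{good}.

Select each block outside $\mathcal B$ independently with probability $\gamma$. An end of a good block sends edges of $M$ to at least $\gamma L/2$ different blocks outside $\mathcal B$, and the expected number of selected blocks among these is at least $2m$. It is less than $m$ with probability at most $4/m\le\gamma/2$. Hence, in some outcome, at most $2\gamma N$ blocks are selected or are good and have such a deficient end.

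Cut the selected blocks into joints, and let $\mathcal C$ be the set of unselected good blocks with no deficient end. At most $(\gamma^2+4\gamma+2\gamma)N\le7\gamma N$ blocks are missing from $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:units}]
We construct units one at a time from unused joints and unused blocks of $\mathcal C$. Every unit will satisfy two conditions:
\begin{enumerate}
\item[(i)] it uses no more joints than blocks of $\mathcal C$;
\item[(ii)] the number of its blocks of $\mathcal C$ outside its load is at most $\gamma$ times the number in its load.
\end{enumerate}
We show that a new unit can be constructed as long as at least $2\gamma N$ blocks of $\mathcal C$ are unused. This suffices. When the process stops, at most $7\gamma N$ blocks are outside $\mathcal C$, fewer than $2\gamma N$ blocks of $\mathcal C$ are unused, and by (ii) at most $\gamma N$ are used but not in a load.

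\medskip\noindent\emph{Step 1: a dense auxiliary graph.}
By (i), at most $N$ joints have been used, and they meet at most $2\ell N$ edges of $M$. So at most $4\ell N/m=\gamma N$ blocks have an end that sends more than $m/2$ edges of $M$ to used joints. This leaves at least $\gamma N$ unused blocks of $\mathcal C$ in which each end sends at least $m/2$ edges of $M$ to unused joints. These edges go to different blocks, and hence to different joints.

Sample each unused joint independently with probability $4/m$. We define a graph $\Lambda$ whose vertices are the sampled joints and whose edges are blocks. For each unused block of $\mathcal C$ in which both ends send an edge of $M$ to a sampled joint, fix one such edge at each end, and regard the block as an edge between the two joints. Since any four blocks induce a forest, $\Lambda$ has no loops or parallel edges.

Each of the $\gamma N$ blocks above becomes an edge with probability at least $1-2e^{-2}>1/2$. There are at most $n/\ell\le2LN/\ell$ joints. Therefore
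\[
\mathbb E\,|E(\Lambda)|>\frac{\gamma N}{2}
\qquad\text{and}\qquad
Cr^2\,\mathbb E\,|V(\Lambda)|\le Cr^2\cdot\frac4m\cdot\frac{2LN}{\ell}=\frac{32\gamma N}{65}.
\]
Some outcome thus has $|E(\Lambda)|>Cr^2|V(\Lambda)|$. By Lemma~\ref{lem:tk}, this $\Lambda$ contains a subdivision of $K_r$.

\medskip\noindent\emph{Step 2: a small clique with a long path.}
Order the branch vertices of the subdivision as $v_1,\dots,v_r$, and let $P_{i,j}$ be its path between $v_i$ and $v_j$. Call the following paths \emph{switching paths}:
\[
P_{i,j}\quad(1\le i<j\le20)
\qquad\text{and}\qquad
P_{i,21},\ P_{i,22},\ P_{i,r}\quad(1\le i\le20).
\]
There are $190+60=250$ of them. Let $R$ be the concatenation of the $r-21=250/\gamma$ paths
\[
P_{21,22},\ P_{22,23},\ \dots,\ P_{r-1,r}.
\]
Under a uniformly random order, all paths $P_{i,j}$ have the same expected number of edges. Hence we can fix an order in which the switching paths together have at most $\gamma|E(R)|$ edges.

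For $i\le20$, let $D_i$ be the block that is the first edge of $P_{i,22}$, starting from $v_i$. Let $U$ be the union of
\begin{itemize}
\item the joints and blocks of $R$,
\item the joints and blocks of all switching paths other than $P_{1,22},\dots,P_{20,22}$, and
\item the blocks $D_1,\dots,D_{20}$.
\end{itemize}
The load is $E(R)$. By Lemma~\ref{lem:backbone}(a), we can greedily choose an edge of $M$ from each $D_i$ to a center so that the twenty centers are different. These edges are the ports. Condition (ii) holds by our choice of the order. Condition (i) holds because the paths in the first two items form a connected subgraph of $\Lambda$ that contains a cycle.

\medskip\noindent\emph{Step 3: routing.}
Consider a nonempty collection of disjoint pairs of ports, and identify the port at $D_i$ with the index $i$. To one pair $\{i,j\}$, assign the path of $\Lambda$ formed by $P_{i,21}$, $R$, and $P_{j,r}$. To each other pair $\{i',j'\}$, assign $P_{i',j'}$. The assigned paths are vertex-disjoint in $\Lambda$, and none of them uses any of $D_1,\dots,D_{20}$.

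We turn the path assigned to a pair $\{a,b\}$ into a path of $G$. Start at the endpoint of port $a$ in $D_a$, walk along $D_a$ to its fixed edge to $v_a$, and enter $v_a$. Then follow the assigned path: in each joint and each block, walk from the fixed edge by which we arrive to the fixed edge by which we leave. Finish through $v_b$ and $D_b$ in the same way.

Each joint and each block is traversed at most once over all pairs, so we obtain vertex-disjoint paths in $G[U]$. The two fixed edges of a block lie at its opposite ends, so the first path contains the middle of every block of $R$. Thus $U$ is a unit.
\end{proof}

\subsection{Assembling the Cycle}

\paragraph*{Construction.}
Take the units of Lemma~\ref{lem:units}. There is at least one, since $10\gamma<1$. Form a graph $H$ from the backbone $B$ by adding one \emph{terminal} vertex for each unit, joined to $B$ by the twenty ports of that unit. Find a closed trail in $H$ that visits every terminal and repeats no vertex of $B$. Replace the visits to each terminal by paths inside its unit.

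\paragraph*{Analysis.}
\thmcubic*

\begin{proof}
Every vertex of $B$ has degree at most three in $H$, because its edges in $H$ are distinct edges of $G$.

We claim that the terminals are $20$-edge-connected in $H$. Delete at most $19$ edges, and for each of them mark one part of $B$ that contains an endpoint of it. No edge inside an unmarked part is deleted, nor any edge between two unmarked parts, nor any port that ends in an unmarked part. By Lemma~\ref{lem:backbone}(b), all unmarked parts remain in one component. The ports of each terminal end in twenty different parts, so every terminal belongs to this component. This proves the claim.

If there are at least two terminals, Lemma~\ref{lem:trail} now provides the closed trail. If there is only one, we use two of its ports and a path in the connected graph $B$.

Each visit of the trail to a terminal uses two ports, and different visits use different ports. Definition~\ref{def:unit} therefore lets us replace these visits by vertex-disjoint paths inside the unit. The units are disjoint from one another and from $B$, so the result is a cycle of $G$.

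This cycle contains the middle of every block in a load. Every other vertex lies in one of at most $10\gamma N$ blocks outside the loads, or in an end of a block. The number of vertices missed is thus at most
\[
10\gamma N\cdot2L+N\cdot2\gamma L=22\gamma NL\le22\gamma n\le\epsilon n.\qedhere
\]
\end{proof}

\section{Regular Graphs of Larger Degree}\label{sec:regular}

For $d\ge4$, we find a subdivision of a cubic graph that has large cyclic connectivity and in which almost every vertex is a branch vertex. It consists of a $2$-factor and a matching. The matching must provide the connectivity while adding only one edge at each vertex, and we obtain it from the following two results.

A graph is \emph{$K$-rigid} if its edges span the generic $K$-dimensional rigidity matroid of the complete graph on its vertex set. We need only that this matroid has rank at most $K$ times the number of vertices, and that a $K$-rigid graph with more than $K$ vertices is $K$-connected; see~\cite{GJKV}.

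\begin{lemma}[Garamv\"olgyi, Jord\'an, Kir\'aly, and Vill\'anyi~\cite{GJKV}]\label{lem:rigid}
Every $10tK(K+1)$-connected graph has $t$ edge-disjoint $K$-rigid spanning subgraphs.
\end{lemma}

\begin{lemma}[Aharoni and Berger~\cite{AB}]\label{lem:ab}
Let a matroid and a graph of maximum degree at most $\Delta$, where $\Delta\geq1$, have the same ground set. If the matroid has $2\Delta$ disjoint bases, then one of its bases is an independent set of the graph.
\end{lemma}

This is the matroid version of the topological Hall theorem in~\cite{AB}, combined with Meshulam's bound~\cite{Meshulam}. Indeed, the independence complex induced on a set $S$ has connectivity parameter $\eta\ge|S|/(2\Delta)$. The disjoint bases show that the matroid obtained by contracting all elements outside $S$ has rank at most $|S|/(2\Delta)$.

\thmregular*

\begin{proof}
Let $d\ge4$. Choose an integer $K\ge\max\{3,1/\epsilon\}$ that is at least the connectivity required by Theorem~\ref{thm:cubic} for $\epsilon/2$. Set $q=40dK(K+1)$ and $k=4d^2q^2$. By Lemma~\ref{lem:basic}, $G$ has girth at least $4dq^2$ and has a $2$-factor $F$.

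\medskip\noindent\emph{A matching that provides connectivity.}
Cut $F$ into paths with between $q$ and $2q$ vertices, called \emph{segments}. By the girth bound, every edge outside $F$ joins two different segments, and two segments are joined by at most one edge. By Lemma~\ref{lem:contract}, the graph $\Gamma$ obtained by contracting the segments is $q$-connected. Lemma~\ref{lem:rigid} shows that its $K$-dimensional rigidity matroid has $4d$ disjoint bases, each of which is a $K$-connected spanning subgraph of $\Gamma$.

Say that two edges of $\Gamma$ conflict if both lie outside $F$ and they share a vertex of $G$. Each edge has at most $2d$ conflicts, so Lemma~\ref{lem:ab} gives a base without conflicts. Its edges outside $F$ form a matching $M_1$ of $G$ with $|M_1|\le Kn/q$.

\medskip\noindent\emph{Extending the matching.}
The graph $G-E(F)$ is $(d-2)$-regular. A perfect matching of its bipartite double cover gives a spanning subgraph whose components are edges or cycles. Hence $G-E(F)$ has a matching $M_0$ that misses at most $n/(4dq^2)$ vertices. Let $M$ consist of $M_1$ and the edges of $M_0$ that share no vertex with $M_1$. The number of vertices missed by $M$ is at most
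\[
\frac{n}{4dq^2}+\frac{2Kn}{q}\le\frac{\epsilon n}{2}.
\]

\medskip\noindent\emph{The cubic graph.}
Let $H=F\cup M$. Contracting the segments of $H$ gives a $K$-connected graph. As $K\ge3$, every segment contains a vertex covered by $M$. Suppressing the vertices of degree two in $H$ therefore gives a connected cubic graph $H'$ in which each edge represents a path of length at most $4q$. The girth bound shows that $H'$ is simple, and $H'$ has at least $(1-\epsilon/2)n$ vertices.

Delete fewer than $K$ edges of $H$, and for each of them mark one segment that contains an endpoint of it. The unmarked segments remain in one component. Every cycle meets at least $4dq^2/(2q)>K$ segments, and so it meets an unmarked one. Hence at most one component contains a cycle. It follows that $H'$ is cyclically $K$-edge-connected.

Theorem~\ref{thm:cubic} gives a cycle in $H'$ of length at least $(1-\epsilon/2)^2n\ge(1-\epsilon)n$. The corresponding cycle of $G$ is at least as long.
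\end{proof}

\appendix

\section{Large Girth Without Cyclic Connectivity}

\obsgirth*

\begin{proof}
Kochol~\cite{Kochol} constructed a $3$-connected cubic graph $H$ of girth at least $g$ that is not $3$-edge-colorable, and hence not Hamiltonian. Let $h=|V(H)|$, and fix a vertex $v$ of $H$. Set $G_0=H$. Obtain $G_{i+1}$ from $G_i$ by replacing every vertex with a copy of $H-v$ and attaching its three edges to the three former neighbors of $v$. This standard operation preserves cubicity and $3$-connectivity, and $G_i$ has $h(h-1)^i$ vertices.

A cycle of $G_{i+1}$ that is not contained in one copy meets each copy in at most one path, since only three edges leave the copy. It therefore projects to a cycle of $G_i$, and by induction every $G_i$ has girth at least $g$. Each of these paths extends through $v$ to a cycle of $H$, so it has at most $h-2$ vertices. By induction again, every cycle of $G_i$ has length at most $h(h-2)^i$. We may thus take $\alpha=\log(h-2)/\log(h-1)$.
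\end{proof}

\end{document}
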